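# Chaos in randomly coupled nonlinear differential equations with elliptic correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ nonlinear differential equations coupled by a Gaussian elliptic matrix with correlation coefficient $0\le\varrho<1$, in the limit $N\to\infty$ and beyond the critical coupling of the linearized system. For a class of rectifying networks and for polynomial Gaussian vector fields we prove chaos at every such $\varrho$ and every supercritical coupling. Nearby trajectories separate exponentially fast, and each trajectory visits new states at a linear rate. The result for Gaussian fields confirms a prediction of Fournier and Urbani. For the $\tanh$ network, in an explicit range of couplings that does not shrink as $\varrho\to1$, we prove that the motion never slows down, and that arbitrarily weak higher order couplings make it chaotic. The main tool is a submultiplicativity estimate for the linearized flow, whose constant is finite when $\varrho<1$.

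**AMS Subject Classification:** 60B20, 60K35, 37D45, 82C44.

## 1. Introduction

The standard rate model [SCS] for $N$ randomly connected neurons is
$$\partial_tu_t=-u_t+gX\phi(u_t),\qquad \mathbb E X_{ij}^2=\frac1N,\quad \mathbb E X_{ij}X_{ji}=\frac{\varrho}{N}\quad(i\ne j),\tag{1.1}$$
where the activation function $\phi$ acts entrywise. A positive $\varrho$ describes an excess of reciprocal connections. Erdős, Krüger and Renfrew [EKR1, EKR2] analyzed the linear case $\phi(x)=x$. The solution decays exponentially below the critical coupling $1/(1+\varrho)$. At this coupling its squared norm decays like $t^{-1/2}$ if $\varrho<1$, and like $t^{-3/2}$ if $\varrho=1$.

Above the critical coupling the nonlinearity decides what happens. For $\varrho=0$, Sompolinsky, Crisanti and Sommers [SCS] predicted chaos. For $\varrho=1$ there is a Lyapunov function, and the motion is expected to become ever slower, as in a spin glass. Whether this glassy behavior survives a weak asymmetry is an old question [CS, CKLP]. Martí, Brunel and Ostojic [MBO] observed a strong slowing down as $\varrho$ increases, and a glassy phase was reported for a related network in [BeM]. Moreover, nearly symmetric random vector fields can have exponentially many stable equilibria [BFK, Ki, FPRU]. Nevertheless, Fournier and Urbani [FU] predicted chaos for every $\varrho<1$. Their evidence came from simulations of (1.1) and from the numerical solution of the mean field equations for a Gaussian vector field.

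Rigorous mean field limits of such dynamics on bounded time intervals go back to [BG, BDG]; see [AB] for a recent non-reciprocal example. The large time behavior is much harder. For $\varrho>0$ the limiting equation contains a memory term whose kernel is itself unknown. Neither the decay of this kernel nor convergence to a stationary state is available a priori.

In this paper we prove the prediction of [FU] for Gaussian vector fields with a nonzero linear part, and for a class of networks with pairwise couplings. We also obtain a partial result for $\phi=\tanh$. Informally, if two initial conditions have squared distance of order $\varepsilon$, then
$$\lim_{N\to\infty}\|u_t-u_t^\varepsilon\|^2\ \ge\ c\,\varepsilon\, e^{\lambda t}$$
until the distance becomes macroscopic. No stationarity is assumed.

The main new estimate concerns the mean square amplification $Z(t,s)$ of a perturbation between the times $s$ and $t$. It reads
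$$Z(t,s)\le K(1+t-v)\,Z(t,v)\,Z(v,s),\qquad s\le v\le t.\tag{1.2}$$
The function $(1+t-s)^{-1/2}$ satisfies (1.2), while $(1+t-s)^{-3/2}$ does not. Thus (1.2) carries the distinction between the two linear decay exponents over to nonlinear trajectories. It is a relative of Haagerup's inequality [Ha] and of its improvement for circular elements [KS]. The ladder expansion in its proof is related to the non-crossing expansion in [GM].

*Notations.* On $\mathbb R^N$ we use $\langle y,z\rangle=\frac1N\sum_iy_iz_i$, the associated norm $\|\cdot\|$, and $\langle y\rangle=\frac1N\sum_iy_i$. The same symbols are used in $L^2$ of a probability space.

Kernels in two time variables are multiplied as integral operators, and $A\circ B$ is their pointwise product. Response kernels $p(t,s)$ vanish for $s>t$. We write $A\le B$ for pointwise inequality and $A\preceq B$ for inequality of quadratic forms. For a function $\alpha$ of time we set $\|\alpha\|_A^2=\iint\alpha(t)A(t,s)\alpha(s)\,dt\,ds$. Finally, $\boldsymbol\delta_s$ is the unit point mass at $(s,s)$.

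## 2. Setup and main results

All our models have the form
$$\partial_tu_t=-m(\|u_t\|^2)\,u_t+gF(\psi(u_t)),\tag{2.1}$$
where either $\psi(u)=\phi(u)$ or $\psi(u)=\phi(u)-\langle\phi(u)\rangle$. We make the following assumptions throughout.

**(A)** (*Gaussian couplings*) We have $F=\sum_{k=1}^d\sqrt{a_k}\,\big(\sqrt{\varrho_k}\,\nabla H_k+\sqrt{1-\varrho_k}\,V_k\big)$, where
$$H_k(y)=\frac{N^{-k/2}}{\sqrt{k+1}}\sum W_{i_0\dots i_k}y_{i_0}\cdots y_{i_k},\qquad V_k(y)_i=N^{-k/2}\sum W'_{ii_1\dots i_k}y_{i_1}\cdots y_{i_k},$$
and all coefficients $W,W'$ are independent standard Gaussians. Here $a_k\ge0$, $a_1=1$, $\varrho_k\in[0,1]$, and $\varrho:=\varrho_1<1$.

**(B)** (*Regularity*) The function $\phi$ is $C^2$, with $0<\phi'\le1$ and bounded $\phi''$. The leak $m$ is locally Lipschitz, with $m(0)=1$.

**(C)** (*Initial data*) The coordinates of $(u_0,u_0^\varepsilon)$ are i.i.d. centered Gaussian pairs, independent of $F$. Both entries have variance $q_0>0$, and their correlation is $1-\varepsilon\in[0,1]$.

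The linear part of $F$ is an elliptic matrix $X$ as in (1.1). We call $F$ *pairwise* if $F(y)=Xy$. The covariance of the field is
$$g^2\,\mathbb E F(y)F(z)^T=f(\langle y,z\rangle)I+\tfrac1N\,w(\langle y,z\rangle)\,zy^T,\tag{2.2}$$
where
$$f(c)=g^2\sum_ka_kc^k,\qquad w(c)=g^2\sum_kk\varrho_ka_kc^{k-1}.$$
The critical coupling of the linearization at the origin is
$$g_c=\frac1{\phi'(0)(1+\varrho)}.$$

Let $u_t$ and $u_t^\varepsilon$ solve (2.1) with the same $F$. By Proposition 3.1 below, the limits in probability
$$D_\varepsilon(t)=\lim_{N\to\infty}\|u_t-u_t^\varepsilon\|^2,\qquad \operatorname{dist}(t,s)=\lim_{N\to\infty}\|u_t-u_s\|$$
exist and are deterministic.

**Definition 2.1.** The system is *chaotic* if there are $c,\lambda>0$ such that the following hold for all $t\ge0$.

1. For every $\varepsilon$ with $\sup_{s\le t}D_\varepsilon(s)\le c$, we have $D_\varepsilon(t)\ge c\,\varepsilon e^{\lambda t}$.
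2. The interval $[0,t]$ contains at least $ct$ times $t_i$ such that $\operatorname{dist}(t_i,t_j)\ge c$ for $i\ne j$.

Property 1 implies that the mean field Lyapunov exponent is positive:
$$\liminf_{t\to\infty}\frac1{2t}\log\,\liminf_{\varepsilon\downarrow0}\frac{D_\var(t)}{D_\varepsilon(0)}\ \ge\ \frac\lambda2,$$
where $D_\var$ stands for $D_\varepsilon$. It also implies that every perturbation becomes macroscopic by time $\lambda^{-1}\log(1/\varepsilon)$. Property 2 excludes convergence to an equilibrium, a limit cycle or a torus. It also excludes any motion whose speed tends to zero.

### 2.1 Rectifying networks

In the first model the couplings are pairwise, the activation is convex, and the leak provides a global gain control. We subtract the mean rate, which amounts to balancing each row of $X$ as in [RA]. An example is the smooth leaky rectifier $\phi(x)=\frac12x+\frac12\log(1+e^x)$.

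**Theorem 2.2** (Chaos in rectifying networks). *Let $F$ be pairwise and $\psi(u)=\phi(u)-\langle\phi(u)\rangle$. Assume that $\phi'\ge\frac12$, $\phi''>0$, and $m(q)\to\infty$ as $q\to\infty$. Then the system is chaotic for every $0\le\varrho<1$, $g>g_c$ and $q_0>0$.*

### 2.2 Gaussian vector fields

In the second model the nonlinearity lies in the couplings. The case $d=2$, $m(q)=1+q$ is the mixed model of [FU].

**Theorem 2.3** (Chaos in Gaussian vector fields). *Let $\psi(u)=u$ and let $F$ not be pairwise. Assume that $m(q)q^{-(d-1)/2}\to\infty$ as $q\to\infty$. Then the system is chaotic for every $0\le\varrho<1$, $g>g_c$ and $q_0>0$.*

Some asymmetry is necessary. If all $\varrho_k$ equal one, this system is the gradient flow of a confining potential. Its path length is then $O(\sqrt t)$, so Property 2 fails.

### 2.3 Saturating networks

Now let $m\equiv1$ and $\psi(u)=\tanh u$. For pairwise $F$ this is (1.1) with $\phi=\tanh$, the network of [SCS, MBO]. Set
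$$U_*=\operatorname{arsinh}(\varrho^{-1/2}),\qquad g_*=\frac{U_*}{\sqrt{1+\varrho}}.$$
We have $g_*>1.24\,g_c$ for all $\varrho<1$, and $g_*=\infty$ for $\varrho=0$.

**Theorem 2.4** (Saturating networks). *Let $0\le\varrho<1$, $g_c<g<g_*$ and $q_0<U_*^2$.*

*(i) If $F$ is pairwise, there is $c>0$ such that for every fixed $t\ge1/c$,*
$$\lim_{N\to\infty}\mathbb P\Big(\int_0^t\|\partial_su_s\|\,ds\ge ct\Big)=1.$$

*(ii) There is $a_*=a_*(g,\varrho,q_0,d)>0$ such that the system is chaotic whenever $0<\sum_{k\ge2}a_k\le a_*$.*

**Remark 2.5.** In all statements the limit $N\to\infty$ is taken first, so they say nothing about times that grow with $N$. For the pairwise $\tanh$ network we do not prove that the Lyapunov exponent is positive. The missing ingredient is a lower bound on the covariance in Case 2 of Lemma 6.1, which we obtain from convexity of $\phi$. We also do not treat $\varrho<0$, or $g\ge g_*$ for $\tanh$.

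### 2.4 Extended strategy of proof

In Section 3 we identify the limit of (2.1) with a single neuron that is driven by Gaussian noise and by its own past. In Section 4 we bound the random response of this neuron in terms of its mean, and we show that the activity stays away from zero.

A small perturbation travels through the network along chains of neurons. In Section 5 we write its amplification as a sum $Z_1$ over such chains. We also introduce a smaller sum $Z_\kappa$, in which all nonlinear effects are damped by a factor $\kappa<1$. A Poincaré inequality shows that $Z_\kappa(t,0)$ still does not decay, and (1.2) holds for $Z_\kappa$ when $\kappa$ is close to one.

In Section 6 we restore the damped terms. This gives a renewal inequality for $Z_1/Z_\kappa$. By (1.2), its kernel is at least $c/\tau$ at time lag $\tau$. Since the harmonic series diverges, $Z_1/Z_\kappa$ grows exponentially, however small $c$ is.

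*Conventions.* The constants $c,K>0$ depend only on the model and may change from line to line. They never depend on time or on $\varepsilon$. We write $K_L$ for a constant that also depends on a window length $L$.

## 3. The mean field limit

### 3.1 The limiting equation

Let $\Omega$ be the probability space of a sequence of independent standard Gaussians, and let $\mathcal H=L^2(\Omega)$. Define
$$\Phi(y)=\bigoplus_{k=1}^dg\sqrt{a_k}\,y^{\otimes k},\qquad\text{so that}\quad\langle\Phi(y),\Phi(z)\rangle=f(\langle y,z\rangle).$$
Fix an isometry $\iota$ from $\bigoplus_k\mathcal H^{\otimes k}$ into the closed linear span of the even-numbered Gaussians. Let $\Lambda$ multiply the $k$-th summand by $\varrho_k$, and put
$$J_y=\Phi'(y)^*\Lambda,\qquad \mathsf F(y)=\iota\Phi(y)+J_y\iota^*y.$$
Then
$$J_y\Phi(z)=w(\langle y,z\rangle)\,z,\qquad\|\mathsf F(y)\|\le g\sum_k\sqrt{a_k}\,(1+k\varrho_k)\|y\|^k.\tag{3.1}$$

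Choose $x_0,x_0^\varepsilon$ in the span of the odd-numbered Gaussians, with the covariance in (C). Let $x_t$ and $x_t^\varepsilon$ solve
$$\partial_tx_t=-m(\|x_t\|^2)\,x_t+\mathsf F(\psi(x_t))\tag{3.2}$$
in $\mathcal H$. The right side is Lipschitz on bounded sets and vanishes at zero. We write
$$y_t=\psi(x_t),\qquad C(t,s)=\langle y_t,y_s\rangle,\qquad\mu_t=m(\|x_t\|^2).$$

Under the hypotheses of each of our theorems there is $\beta\in(0,1]$ such that
$$\sup_t\|x_t\|\le K,\qquad \inf_t\mathbb E\log\phi'(x_t)\ge\log\beta,\qquad\gamma:=\frac{1-\beta}{\beta g^2}\sup_{t,s}w(C(t,s))<1.\tag{3.3}$$
In Theorems 2.2 and 2.3, boundedness follows from (3.1) and the growth of $m$. We take $\beta=\frac12$ and $\beta=1$, which give $\gamma=\varrho$ and $\gamma=0$, respectively.

In Theorem 2.4, choose $U\in[\sqrt{q_0},U_*)$ with $g(1+\varrho)\tanh U<U$. This is possible because $g<g_*$. Since $\varrho\sinh^2U<1$, for small $a_*$ we have
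$$g\sum_k\sqrt{a_k}\,(1+k\varrho_k)\tanh U<U,\qquad w(1)\sinh^2U<g^2.$$
The functions $\tanh^2\sqrt q$ and $\log\cosh\sqrt q$ are concave in $q$. The first gives $\|y_t\|\le\tanh\|x_t\|$, so that $\|x_t\|\le U$ for all $t$ by (3.1). The second then gives (3.3) with $\beta=\cosh^{-2}U$.

We say that a finite family of random vectors in $\mathbb R^N$ *converges* to a family in $\mathcal H$ if the joint empirical distribution of its coordinates converges to the joint law, in probability and in the quadratic Wasserstein distance. This implies convergence of inner products. It is preserved by entrywise Lipschitz maps, by errors of norm $o(1)$, and by adjoining an independent Gaussian vector.

**Proposition 3.1** (Mean field limit). *Over any finite set of times, $(u_t,u_t^\varepsilon)$ converges to $(x_t,x_t^\varepsilon)$.*

The proof combines the conditioning technique of [Bo, BaM], used for elliptic matrices in [GHN], with a time discretization as in [CCM]. Operator descriptions similar to (3.2) appear in [YL].

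*Proof.* By the usual net argument, the Gaussian tensors in (A) have injective norm $O(\sqrt N)$ with probability tending to one. On this event $F$ is Lipschitz on each ball, uniformly in $N$.

Apply the Euler scheme with step $\tau$ to both (2.1) and (3.2). At each evaluation of the field, add $\tau\xi$ to its argument. Here $\xi$ is a fresh standard Gaussian vector in (2.1), and a fresh odd-numbered Gaussian in (3.2). By Gronwall's inequality, both schemes have error $O(\tau)$ on bounded time intervals as long as they stay in a fixed ball. In view of (3.3), it suffices to prove convergence of the schemes.

List the arguments of the field, for both initial conditions together, as $y^1,y^2,\dots$ in $\mathbb R^N$ and $\mathsf y^1,\mathsf y^2,\dots$ in $\mathcal H$. Put $\mathsf e^j=\iota\Phi(\mathsf y^j)$ and $c_{ji}=\langle\mathsf y^j,\mathsf y^i\rangle$.

Inductively, $\mathsf y^j-\tau\xi^j$ is a function of the initial data and of $\xi^i,\mathsf e^i$ with $i<j$. Hence the $\mathsf y^j$ are linearly independent. Moreover, any element of the range of $\iota$ that is orthogonal to these $\mathsf e^i$ is independent of $\mathsf y^j$. Thus there are numbers $\alpha_{ji}$, vanishing for $i\ge j$, such that
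$$\iota^*\mathsf y^j=\sum_i\alpha_{ji}\Phi(\mathsf y^i),\qquad\mathsf F(\mathsf y^j)=\mathsf e^j+\sum_iw(c_{ji})\alpha_{ji}\mathsf y^i.$$

Define $e^j=gF(y^j)-\sum_iw(c_{ji})\alpha_{ji}y^i$. Suppose that the initial data, all the $\xi^i$, and $e^1,\dots,e^{j-1}$ converge jointly. Then $y^1,\dots,y^j$ converge jointly with them. We condition on these vectors. Each $y^i$ is determined by the earlier evaluations, so $F$ is a Gaussian field conditioned on its values at the fixed points $y^i$, $i<j$. By (2.2), the conditional mean of $gF(z)$ is
$$\sum_{i<j}\Big[f(\langle z,y^i\rangle)\,\ell^i+w(\langle z,y^i\rangle)\,\langle z,\ell^i\rangle\,y^i\Big],$$
where the vectors $\ell^i$ are determined by matching the observed values. The matrix of this linear system is the covariance of the observations. It dominates $g^2(1-\varrho)(\langle y^i,y^l\rangle)_{i,l}\otimes I$, so its inverse stays bounded.

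Let $\Gamma=(f(c_{il}))_{i,l<j}$ and $\hat\ell=\Gamma^{-1}e$. Then $\langle y^l,\hat\ell^i\rangle\to\alpha_{li}$ for $l\le j$. Hence $\hat\ell$ solves the system up to $o(1)$, and $\ell=\hat\ell+o(1)$. The conditional mean of $e^j$ is therefore
$$\sum_{i<j}f(c_{ji})(\Gamma^{-1}e)^i+o(1).$$

The terms containing $w$ in (2.2) have rank one. Thus the conditional covariance of $e^j$ is bounded and, up to a matrix of bounded rank, is a multiple of the identity. The multiple converges to the conditional variance of $\mathsf e^j$ given $\mathsf e^1,\dots,\mathsf e^{j-1}$. This is exactly the Gaussian regression of $\mathsf e^j$ on its predecessors, which completes the induction. $\square$

In particular, the pair of processes $(x,x^\varepsilon)$ is exchangeable.

### 3.2 The single neuron process

The process $\eta_t=\iota\Phi(y_t)$ is centered Gaussian, has covariance $f(C)$, and is independent of $x_0$. It is Lipschitz in $L^2$, so it has a continuous version. Write $y_t=\phi(x_t)-\bar\phi_t$, where $\bar\phi_t$ is deterministic.

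**Lemma 3.2** (Single neuron equation). *The process $x$ solves*
$$\partial_tx_t=-\mu_tx_t+\eta_t+\int_0^t\Sigma(t,v)\big(\phi(x_v)-\bar\phi_v\big)\,dv,\qquad\Sigma=w(C)\circ R,\tag{3.4}$$
*where $R=\mathbb E\,r$, $r(t,s)=\phi'(x_t)\tilde r(t,s)$, and*
$$\partial_t\tilde r(t,s)=-\mu_t\tilde r(t,s)+\int_s^t\Sigma(t,v)r(v,s)\,dv,\qquad\tilde r(s,s)=1.\tag{3.5}$$
*Moreover, $\mathbb E x_t=\mathbb E y_t=0$, $C>0$, and almost surely*
$$e^{-K(t-s)}\le\tilde r(t,s)\le e^{K(t-s)}.\tag{3.6}$$

*Proof.* Regard $\mu,C,\bar\phi,x_0,\eta$ as given. For any kernel $R$, equations (3.4) and (3.5) define a process $\hat x$ and a new kernel $\mathbb E r$. This map preserves the set $|R(t,s)|\le\bar R(t-s)$, where
$$\bar R(\tau)=e^{K\tau}\sum_{n\ge0}\frac{(K\tau^2)^n}{n!\,(n+1)!}$$
solves $\bar R'=K\bar R+K\bar R*\bar R$. By Gronwall's inequality and the boundedness of $\phi''$, the map is a contraction on bounded time intervals in an exponentially weighted supremum norm. Let $R$ be its fixed point. Then $|\tilde r|\le\bar R$, which gives the upper bound in (3.6).

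Let $\hat y_t=\phi(\hat x_t)-\bar\phi_t$. Its derivative with respect to $\eta_v$ is $r(t,v)$. Gaussian integration by parts gives $\iota^*\hat y_t=\int_0^tR(t,v)\Phi(y_v)\,dv$, and hence $J_{y_t}\iota^*\hat y_t=\int_0^t\Sigma(t,v)y_v\,dv$. Therefore
$$\partial_t(x_t-\hat x_t)=-\mu_t(x_t-\hat x_t)+J_{y_t}\iota^*(y_t-\hat y_t)+\int_0^t\Sigma(t,v)(y_v-\hat y_v)\,dv,$$
and Gronwall's inequality shows that $x=\hat x$. The means vanish by centering in Theorem 2.2, and by oddness in the other two theorems.

We now view $x$ as a function of the Gaussian input $\omega=x_0\delta_0+\eta_t\,dt$, whose covariance is
$$Q=q_0\boldsymbol\delta_0+f(C).$$
The derivatives of $x$ and $y$ with respect to $\omega$ are $\tilde r$ and $r$. Let $\omega'$ be a jointly Gaussian copy of $\omega$ with symmetric cross-covariance $Q'$, and mark its outputs by primes. Gaussian interpolation gives
$$\mathbb E[y_ty_s]-\mathbb E[y_ty_s']=\int_0^1\mathbb E_\theta\big[r(Q-Q')r'^*\big](t,s)\,d\theta,\tag{3.7}$$
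where under $\mathbb E_\theta$ the cross-covariance is $\theta Q+(1-\theta)Q'$. The same formula holds for $x$, with $\tilde r$ in place of $r$.

We have $C(0,0)>0$. If $C\ge0$ on $[0,t]^2$, then the fixed point iteration preserves $R\ge0$ there, so the lower bound in (3.6) holds there. Then (3.7) with $Q'=0$ shows that $C>0$ on $[0,t]^2$. By continuity, this extends to all times. $\square$

Variation of constants in (3.5) gives, for $b\le v\le a$,
$$\tilde r(a,b)=\tilde r(a,v)\tilde r(v,b)+\int_v^a\!da_1\int_b^v\!db_1\;\tilde r(a,a_1)\,w(C(a_1,b_1))\,R(a_1,b_1)\,r(b_1,b).\tag{3.8}$$
In particular, by (3.6),
$$\tilde r(a,b)\ge e^{-K(a-v)}\tilde r(v,b),\qquad\tilde r(a,b)\ge e^{-K(v-b)}\tilde r(a,v).\tag{3.9}$$
The second inequality also holds for $r$ and $R$.

## 4. Bounds on the response and on the activity

**Lemma 4.1** (Domination by the mean response). *Almost surely,*
$$r\le\tilde r\le\bar r:=\beta^{-1}\sum_{n\ge0}\gamma^n(gR)^{2n}R.$$

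*Proof.* Let $p_0(t,s)=\exp(-\int_s^t\mu)$, and let $\mathfrak D$ be multiplication by $\phi'(x_t)$. By (3.5),
$$\tilde r=\sum_{n\ge0}p_0(\Sigma\mathfrak Dp_0)^n,\qquad r=\mathfrak D\tilde r.\tag{4.1}$$
For a number $b$, let $p_b$ be the first series with $\mathfrak D$ replaced by $b$. Then $\tilde r\le p_1$.

By Jensen's inequality and (3.3), any product of $n$ values of $\phi'(x)$ has expectation at least $\beta^n$. Hence $R\ge\beta p_\beta$. We insert this bound, together with $(1-\beta)\Sigma\le\gamma\beta g^2R$, into the resolvent expansion
$$p_1=\sum_{n\ge0}p_\beta\big((1-\beta)\Sigma p_\beta\big)^n.$$
This proves the claim. $\square$

**Lemma 4.2.** *Let $A,B$ be nonnegative, positive semidefinite kernels with $A\succeq RBR^*$ and $B\succeq g^2A$. The kernel $B$ may contain a point mass. Then, for any two realizations $\tilde r,\tilde r'$,*
$$(\tilde rB\tilde r'^*)(s,s)\le K\iint_{[s,s+1]^2}A.$$

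*Proof.* Let $\alpha=\mathbf 1_{[s,s+1]}$. By (3.9) and Lemma 4.1, both $\tilde r(s,\cdot)$ and $\tilde r'(s,\cdot)$ are at most $K\alpha\bar r$. The left side is therefore at most $K\|\alpha\bar r\|_B^2$.

For every function $\zeta$, the hypotheses give $\|\zeta\,gR\|_A\le\|\zeta R\|_B\le\|\zeta\|_A$. Summing the series for $\bar r$ yields $\|\alpha\bar r\|_B\le\beta^{-1}(1-\gamma)^{-1}\|\alpha\|_A$. $\square$

The projection of $y$ onto the first Wiener chaos is $R\omega$. Hence
$$C\succeq RQR^*\succeq g^2RCR^*,\tag{4.2}$$
and Lemma 4.2 applies to $(A,B)=(C,Q)$. Together with (3.7), it gives
$$\|x_s\|^2\le K\iint_{[s,s+1]^2}C.\tag{4.3}$$

The next lemma is the only place where we use $g>g_c$.

**Lemma 4.3** (The activity persists). *We have $\|x_t\|\ge c$ for all $t$. For $|t-s|\le1$ we also have $C(t,s)\ge c$, and $(\tilde rQ\tilde r'^*)(t,s)\ge c$ for any two realizations.*

*Proof.* Let $g_0=g\phi'(0)$. The response $S$ of the linearized system solves $S'=-S+\varrho g_0^2\,S*S$ with $S(0)=1$.

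We claim that $g_0^nS^{*n}(\tau)$ is unbounded in $(n,\tau)$. Otherwise the Laplace transform $\chi=g_0\hat S(z)$ would lie in $(0,1]$ for every $z>0$. The equation for $S$ would then give
$$1+z=g_0(\chi^{-1}+\varrho\chi)\ge g_0(1+\varrho)=g/g_c,$$
which is false for small $z$. Since $e^\tau S^{*n}(\tau)$ is nondecreasing, for any $M$ there are $n$ and $L\ge1$ such that $g_0^nS^{*n}\ge2M$ on $[L-1,L]$.

The Lipschitz property of (3.2) gives $e^{-K\tau}\|x_s\|\le\|x_{s+\tau}\|\le e^{K\tau}\|x_s\|$. Hence, by (3.5) and Gronwall's inequality,
$$gR(s+a,s+b)\to g_0S(a-b)\qquad\text{as }\|x_s\|\to0,$$
uniformly in $s$ and in $0\le b\le a\le L$. If $\|x_s\|$ is small enough, then (4.2), positivity and (4.3) give
$$\|x_{s+L}\|^2\ge C(s+L,s+L)\ge\|(gR)^n(s+L,\cdot)\|_C^2\ge K^{-1}M^2\|x_s\|^2.$$
Choosing $M^2\ge K$ proves the first claim.

The bound on $\tilde rQ\tilde r'^*$ now follows from (3.6) and (4.3), applied to the unit interval preceding $\min(t,s)$. If $\min(t,s)<1$, we use the term $q_0\boldsymbol\delta_0$ instead. The bound on $C$ follows from (3.7), because $\mathbb E_\theta[\phi'(x_t)\phi'(x_s')]\ge\beta^2$. $\square$

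## 5. Chains and submultiplicativity

### 5.1 Chain sums

Let $h$ be a kernel, and let $(p,p')$ and $(\tilde p,\tilde p')$ be pairs of random response kernels. Write $\mathcal K[A]=\mathbb E[pAp'^*]$ and $\tilde{\mathcal K}[A]=\mathbb E[\tilde pA\tilde p'^*]$. The associated *chain sum* is
$$Z(t;v,v')=\sum_{n\ge0}\int\mathbb E\big[\tilde p(t,t_1)\tilde p'(t,t_1')\big]\prod_{i=1}^nh(t_i,t_i')\,\mathbb E\big[p(t_i,t_{i+1})p'(t_i',t_{i+1}')\big]\,dt_i\,dt_i',$$
where $(t_{n+1},t_{n+1}')=(v,v')$. We abbreviate $Z(t,s)=Z(t;s,s)$. The times are ordered, so for locally bounded kernels the series converges locally uniformly. Telescoping gives, for any $A$,
$$\tilde{\mathcal K}[A](t,t)=\iint Z(t;v,v')\,\big(A-h\circ\mathcal K[A]\big)(dv,dv').\tag{5.1}$$

For $\kappa\in[\frac12,1]$, let $r^\kappa$ equal $r$ with probability $\kappa$, and $R$ otherwise, according to an independent coin toss. Let $Z_\kappa$ be the chain sum with $\tilde p=\tilde p'=\tilde r$, $p=p'=r^\kappa$, and
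$$h_\kappa=\kappa f'(C)+(1-\kappa)\frac{f(C)}C.$$
The corresponding operator is
$$\mathcal K_\kappa[A]=\kappa\,\mathbb E[rAr^*]+(1-\kappa)RAR^*.$$

The kernel $h_\kappa$ is bounded, positive semidefinite, and at least $g^2$. Write $h_\kappa(t,s)=\langle e_t,e_s\rangle$ for a continuous curve $e$ in a Hilbert space. For independent kernels $p_0,\dots,p_n$, which we call *letters*, define the *word*
$$[p_0,\dots,p_n](t,s)=\int p_0(t,t_1)\cdots p_n(t_n,s)\;e_{t_1}\otimes\dots\otimes e_{t_n}\;dt_1\cdots dt_n.$$
We measure words in the $L^2$ norm, and different letters always denote independent copies. Then
$$Z_\kappa(t,s)=\sum_{n\ge0}z_n(t,s)^2,\qquad z_n=\big\|[\tilde r,r^\kappa,\dots,r^\kappa]\big\|\quad(n+1\text{ letters}).$$
The same representation shows that $Z_\kappa(t;\cdot,\cdot)$ is positive semidefinite. Jensen's inequality and $h_\kappa\le h_1$ give $Z_\kappa\le Z_1$. By (3.6), with $\tau=t-s$,
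$$z_0\ge e^{-K\tau},\qquad z_n\le e^{K\tau}\frac{(K\tau)^n}{n!}.\tag{5.2}$$

**Lemma 5.1.** *For $\kappa\ge\frac12$ we have $Z_\kappa(t,0)\ge c$ for all $t$.*

*Proof.* We use the Gaussian variance inequality
$$\operatorname{Var}Y\le(1-\kappa)|\mathbb E\nabla Y|^2+\kappa\,\mathbb E|\nabla Y|^2.$$
It holds because the right side weights the first Wiener chaos by $1$, and the $n$-th by $\kappa n\ge1$ for $n\ge2$. Applied to linear combinations of the $y_t$, it gives $C\preceq\mathcal K_\kappa[Q]$.

Since $f(C)\preceq h_\kappa\circ C$, the Schur product theorem yields $Q-h_\kappa\circ\mathcal K_\kappa[Q]\preceq q_0\boldsymbol\delta_0$. By the Poincaré inequality and (5.1),
$$\|x_t\|^2\le\mathbb E[\tilde rQ\tilde r^*](t,t)\le q_0Z_\kappa(t,0).$$
Lemma 4.3 concludes the proof. $\square$

### 5.2 Cutting a chain

Since $\varrho<1$ and $C$ is nonnegative and bounded, there is $\vartheta<1$ such that $w(C)\le\vartheta f'(C)$. From now on we fix $\kappa\in[\frac12,1)$ with
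$$\nu:=\vartheta/\kappa^2<1.$$

**Proposition 5.2** (Submultiplicativity). *For all $s\le v\le t$,*
$$Z_\kappa(t,s)\le K(1+t-v)\,Z_\kappa(t,v)\,Z_\kappa(v,s).$$

*Proof.* We first expand a single response across the time $v$. Multiplying (3.8) by $\phi'(x_a)$ and taking expectations gives
$$R(a,b)=\mathbb E[r(a,v)\tilde r(v,b)]+\int_v^a\!\!\int_b^v\mathbb E[r(a,a_1)r(b_1,b)]\,w(C(a_1,b_1))\,R(a_1,b_1)\,db_1\,da_1.$$
We insert this identity repeatedly into (3.8). The remainder tends to zero because the times are ordered. We then bound the outermost and the innermost responses by $\bar r$.

It follows that each of $\tilde r(a,b)$, $r(a,b)$ and $R(a,b)$ is at most the deterministic quantity $\sum_{j\ge0}T_j(a,b)$. Here $T_0(a,b)=\bar r(a,v)\bar r(v,b)$ and, for $j\ge1$,
$$T_j(a,b)=\int\bar r(a,a_1)\,\bar r(b_1,b)\;\bar r(a_j,v)\,\bar r(v,b_j)\prod_{i=1}^jw(C(a_i,b_i))\prod_{i=1}^{j-1}\mathbb E\big[r(a_i,a_{i+1})\,r(b_{i+1},b_i)\big].$$
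The integral runs over $a>a_1>\dots>a_j>v>b_j>\dots>b_1>b$.

Next we record how the norm of a word changes when letters are replaced. All letters and all inner products $\langle e_t,e_s\rangle$ are nonnegative, so the norm is monotone in each letter. Moreover:

- Replacing $R$ by $r^\kappa$, or $r^\kappa$ by $\tilde r$, does not decrease the norm. This follows from Jensen's inequality and $r\le\tilde r$.
- Replacing $r$ by $r^\kappa$ decreases the norm by at most a factor $\sqrt\kappa$.
- A letter $(gR)^{2n}R$ may be replaced by $2n+1$ letters $R$ without decreasing the norm, because $g^2\le h_\kappa$.

Consider a word with $n+1$ letters, of which at most two are $\bar r$, at most $j$ are $r$, and the others are $r^\kappa$ or an initial $\tilde r$. By these rules and the series for $\bar r$, its norm is at most
$$\kappa^{-j/2}\zeta_n,\qquad\zeta_n:=\beta^{-2}\sum_{i\ge0}(i+1)\gamma^iz_{n+2i}.\tag{5.3}$$

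Now split the word defining $z_n(t,s)$ according to the letter whose time interval contains $v$. Suppose that $k$ letters precede it and $l=n-k$ follow it. We bound this letter by $\sum_jT_j$ and use
$$w(C(a_i,b_i))\le\frac\vartheta\kappa\,\langle e_{a_i},e_{b_i}\rangle.$$
The $j$-th term becomes $(\vartheta/\kappa)^j$ times a partial contraction of two words of the type just considered. One lives on $[v,t]$ and has $k+j+1$ letters. The other lives on $[s,v]$ and has $j+l+1$ letters. They are contracted over the $j$ pairs $e_{a_i},e_{b_i}$ and over the randomness of the letters $r$ in $T_j$.

By the Cauchy–Schwarz inequality, the norm of a contraction is at most the product of the norms. Marking quantities on $[v,t]$ by $+$ and those on $[s,v]$ by $-$, we obtain from (5.3)
$$z_n(t,s)\le\sum_{j\ge0}\nu^j\sum_{k+l=n}\zeta^+_{k+j}\,\zeta^-_{j+l}.$$
Young's inequality and $\gamma<1$ give
$$\|z(t,s)\|_{\ell^2}\le\frac1{1-\nu}\|\zeta^+\|_{\ell^1}\|\zeta^-\|_{\ell^2}\le K\|z^+\|_{\ell^1}\|z^-\|_{\ell^2}.$$
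By (5.2), the terms $z_n^+$ with $n\ge K(1+t-v)$ sum to at most $z_0^+$ when $K$ is large. Hence $\|z^+\|_{\ell^1}^2\le K(1+t-v)\|z^+\|_{\ell^2}^2$, which completes the proof. $\square$

## 6. Long time asymptotics

The main results follow from two lemmas, which we prove afterwards. The first compares the full chain sum with the damped one.

**Lemma 6.1** (Exponential gain). *There is $\lambda_0>0$ such that, in the settings of Theorems 2.2, 2.3 and 2.4(ii),*
$$Z_1(t,s)\ge\tfrac14e^{\lambda_0(t-s)}Z_\kappa(t,s)\qquad\text{for all }s\le t.\tag{6.1}$$
*In the setting of Theorem 2.4(i), for every $L$ there is $\sigma>0$ such that (6.1) holds whenever $t-s\le L$ and $\sup_{v\in[s,t]}\|x_v-x_s\|\le\sigma$. The constant $\lambda_0$ does not depend on $L$.*

The second transfers the growth to finite perturbations.

**Lemma 6.2.** *For every $L\ge2$ there is $\sigma_L>0$ with the following property. If $D_\varepsilon\le\sigma_L$ on $[0,s+L]$, then*
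$$D_\varepsilon(s+L)\ge c_0\,Z_1(s+L,s+1)\,D_\varepsilon(s).$$
*The constant $c_0>0$ does not depend on $L$.*

### 6.1 Proof of Theorems 2.2, 2.3 and 2.4

For $j\ge0$ set
$$I_j=[jL+1,(j+1)L],\qquad\Pi_n=\prod_{j<n}c_0Z_1\big((j+1)L,\,jL+1\big).$$
We apply Proposition 5.2 at the endpoints of all the $I_j$, and we bound the remaining unit intervals by (5.2). Together with Lemma 5.1, this gives
$$c\le Z_\kappa(nL,0)\le\prod_{j<n}KL\,Z_\kappa\big((j+1)L,\,jL+1\big).$$
Suppose that (6.1) holds on at least half of the intervals $I_0,\dots,I_{n-1}$. On the others we use $Z_1\ge Z_\kappa$. Then
$$\Pi_n\ge c\,(KL)^{-n}e^{\lambda_0(L-1)n/2}\ge ce^n,\tag{6.2}$$
provided that $L$ is a sufficiently large constant. We fix such an $L$, and from now on the constants in this subsection may depend on it. In Theorems 2.2, 2.3 and 2.4(ii), the bound (6.2) holds for every $n$.

By the Lipschitz property of (3.2),
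$$D_\varepsilon(t)\le e^{K|t-s|}D_\varepsilon(s).\tag{6.3}$$
If $D_\varepsilon\le\sigma_L$ on $[0,nL]$, then Lemma 6.2 gives
$$D_\varepsilon(nL)\ge\frac{\Pi_n}{\Pi_i}\,D_\varepsilon(iL),\qquad0\le i\le n.\tag{6.4}$$
Since $D_\varepsilon(0)=2q_0\varepsilon$, Property 1 of Definition 2.1 follows from (6.2)–(6.4).

For Property 2, let $n_0=0$, and let $n_{k+1}$ be the first index at which $\Pi_{n_{k+1}}\ge4\Pi_{n_k}$. The ratios $\Pi_{j+1}/\Pi_j$ are bounded by (5.2). Hence, if (6.2) holds for some $n$, then at least $cn$ of the indices $n_k$ lie in $[0,n]$.

Fix $k$ and put $t=n_kL$. The function $\varepsilon\mapsto\max_{s\le t}D_\varepsilon(s)$ is continuous. It vanishes at $\varepsilon=0$ and is at least $2q_0$ at $\varepsilon=1$. We can therefore choose $\varepsilon$ so that this maximum equals $\min(\sigma_L,q_0)$.

Since $\Pi_{n_k}=\max_{i\le n_k}\Pi_i$, (6.3) and (6.4) show that $D_\varepsilon(t)\ge c$. For $t'=n_lL$ with $l<k$, (6.4) also gives $D_\varepsilon(t')\le D_\varepsilon(t)/4$. The two copies have the same law, so the triangle inequality yields
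$$2\operatorname{dist}(t,t')\ge\sqrt{D_\varepsilon(t)}-\sqrt{D_\varepsilon(t')}\ge c.$$
This proves Property 2, and hence Theorems 2.2, 2.3 and 2.4(ii).

For Theorem 2.4(i), let $n=\lfloor t/L\rfloor$. If (6.1) holds on at least half of $I_0,\dots,I_{n-1}$, the preceding argument gives $cn$ separated points on the trajectory. Otherwise, by Lemma 6.1, the trajectory moves by more than $\sigma$ within each of at least $n/2$ disjoint intervals.

In both cases some polygon inscribed in $(x_s)_{s\le t}$ has length at least $cn$. By Proposition 3.1, the length of the corresponding polygon inscribed in $(u_s)_{s\le t}$ converges to the same value. This proves the claim. $\square$

### 6.2 Proof of Lemma 6.1

Fix $s$, and let $B$ and $G$ solve
$$B=\boldsymbol\delta_s+h_1\circ G,\qquad G=\mathcal K_1[B].$$
By the Neumann series, both are nonnegative and positive semidefinite. They satisfy $G\succeq RBR^*$ and $B\succeq g^2G$. By (5.1), $Z_1(t,s)=\mathbb E[\tilde rB\tilde r^*](t,t)$. Hence Lemma 4.2 gives
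$$\iint_{[j,j+1]^2}G\ge c\,Z_1(j,s),\qquad j\ge s.\tag{6.5}$$

Applying (5.1) again, now with the parameter $\kappa$, we obtain
$$Z_1(t,s)=Z_\kappa(t,s)+\iint Z_\kappa(t;v,v')\,(E_1+E_2)(v,v')\,dv\,dv',\tag{6.6}$$
where
$$E_1=(h_1-h_\kappa)\circ G,\qquad E_2(v,v')=(1-\kappa)\,h_\kappa(v,v')\iint\operatorname{Cov}\big(r(v,b),r(v',b')\big)\,B(db,db').$$
Both $E_1$ and $E_2$ are positive semidefinite, so each contributes a nonnegative amount to (6.6). By (3.9), $Z_\kappa(t;v,v')\ge cZ_\kappa(t,j+2)$ whenever $v,v'\in[j,j+2]$ and $j+2\le t$.

We claim that
$$Z_1(t,s)\ge\tfrac12Z_\kappa(t,s)+c\sum_jZ_\kappa(t,j+2)\,Z_1(j,s),\tag{6.7}$$
where the sum runs over $j\in\{s,s+1,\dots\}$ with $j\le t-2$.

*Case 1: $F$ is not pairwise.* The kernel
$$h_1-h_\kappa=(1-\kappa)g^2\sum_k(k-1)a_kC^{k-1}$$
is nonnegative. By Lemma 4.3, it is at least $c$ on each square $[j,j+1]^2$. We discard $E_2$, restrict $E_1$ to these squares, and use (6.5). This proves (6.7).

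*Case 2: the rectifying network.* By (4.1), $r$ is a positive combination of products of values of $\phi'(x)$. Since $\phi''>0$ and $\tilde r\ge0$, each product is an increasing function of $\omega$. Since $Q\ge0$, Gaussian interpolation shows that any two such products have nonnegative covariance, as in [Pi].

Thus the covariance in $E_2$ is nonnegative. For $v,v'\in[j+1,j+2]$ and $b,b'\in[j,j+1]$, we keep only the terms $n=0$ in (4.1) and get
$$\operatorname{Cov}\big(r(v,b),r(v',b')\big)\ge c\int_0^1\mathbb E_\theta\big[\phi''(x_v)\phi''(x'_{v'})\,(\tilde rQ\tilde r'^*)(v,v')\big]\,d\theta\ge c.$$
The last step uses Lemma 4.3. It also uses that $x_v$ and $x'_{v'}$ lie in a fixed compact set with probability at least $\frac12$, and that $\phi''\ge c$ on this set. Since $B\ge g^2G$, (6.7) follows from (6.5).

*Case 3: the pairwise $\tanh$ network on a slow interval.* We first show that $\operatorname{Var}\phi'(x_s)\ge c$. By Lemma 4.2, $(\tilde rQ\tilde r^*)(s,s)\le K$ almost surely. Apply the Poincaré inequality to the symmetric variable $x_s$, truncated at $\pm a$. This gives
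$$a^2\,\mathbb P(|x_s|>a)\le K\,\mathbb P(|x_s|\le a),$$
so $\mathbb P(|x_s|\le a)\ge a^2/(K+a^2)$. On this event $\phi'(x_s)\ge1-a^2$. On the other hand, $\mathbb E\phi'(x_s)=1-C(s,s)\le1-c$ by Lemma 4.3. A small fixed $a$ gives the variance bound.

Let $r^\circ$ be given by (4.1), with the same $\Sigma$, but with $\mathfrak D$ replaced by the time-independent random variable $\phi'(x_s)$. On an interval as in the lemma, $\mathbb E|r-r^\circ|\le K_L\sigma$. The kernel $r^\circ$ is a power series in $\phi'(x_s)$ with nonnegative coefficients. Hence
$$\operatorname{Cov}\big(r^\circ(v,b),r^\circ(v',b')\big)\ge p_0(v,b)\,p_0(v',b')\operatorname{Var}\phi'(x_s).$$
We can now argue as in Case 2, with an additive error $K_L\sigma$ in (6.6). By (5.2), this error is at most $\frac12Z_\kappa(t,s)$ when $\sigma$ is small. This proves (6.7) with $c$ independent of $L$, and it also proves (6.7) with $t$ replaced by any time in $[s,t]$.

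*The renewal inequality.* Set $Y(t)=Z_1(t,s)/Z_\kappa(t,s)$. Two applications of Proposition 5.2 give
$$Z_\kappa(t,s)\le K(t-j)\,Z_\kappa(t,j+2)\,Z_\kappa(j,s).$$
Therefore (6.7) implies
$$Y(t)\ge\frac12+c\sum_j\frac{Y(j)}{t-j}.$$
Choose an integer $M$ with $c\sum_{i=3}^M1/i\ge2$. For $t\ge s+M$ we then have $Y(t)\ge2\inf_{[t-M,\,t-2]}Y$. By induction, $Y(t)\ge2^{\lfloor(t-s)/M\rfloor-1}$. This gives (6.1) with $\lambda_0=M^{-1}\log2$. $\square$

### 6.3 Proof of Lemma 6.2

The processes $x$ and $x^\varepsilon$ have the same law, so they solve (3.4) with the same $\mu$, $\bar\phi$ and $\Sigma$. Put
$$\Delta(v,v')=C(v,v')-\langle y_v,y_{v'}^\varepsilon\rangle=\tfrac12\langle y_v-y_v^\varepsilon,\;y_{v'}-y_{v'}^\varepsilon\rangle.$$
The inputs of the two copies have cross-covariance $Q-B$, where
$$B=\varepsilon q_0\boldsymbol\delta_0+h^\varepsilon\circ\Delta,\qquad h^\varepsilon=\int_0^1f'(C-\theta\Delta)\,d\theta.$$

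Let $\mathcal K^\varepsilon$, $\tilde{\mathcal K}^\varepsilon$ and $Z^\varepsilon$ be built from $h^\varepsilon$ and from the pairs $(r,r')$ and $(\tilde r,\tilde r')$ under the law $\int_0^1\mathbb E_\theta\,d\theta$. By (3.7),
$$\Delta=\mathcal K^\varepsilon[B],\qquad\tfrac12D_\varepsilon(t)=\tilde{\mathcal K}^\varepsilon[B](t,t).\tag{6.8}$$
Let $t=s+L$. On $[0,t]^2$ we have $|\Delta|\le\sigma_L$, so $h^\varepsilon\ge g^2/2$ if $\sigma_L$ is small. The Neumann series then shows that $\Delta$ and $B$ are nonnegative there.

The kernel $2B$ is the covariance of the difference of the two inputs. Its component $k=1$ shows that $B\succeq g^2\Delta$. Projecting $y-y^\varepsilon$ onto the first Wiener chaos shows that $\Delta\succeq RBR^*$. Lemma 4.2 therefore gives
$$D_\varepsilon(s)\le K\iint_{[s,s+1]^2}\Delta.$$

Now iterate (6.8). Keep only those terms in which the first pair of times outside $(s+1,t)^2$ lies in $[s,s+1]^2$. By (3.9),
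$$D_\varepsilon(t)\ge c\,Z^\varepsilon(t,s+1)\iint_{[s,s+1]^2}\Delta\ \ge\ c\,Z^\varepsilon(t,s+1)\,D_\varepsilon(s),$$
with $c$ independent of $L$.

It remains to compare $Z^\varepsilon$ with $Z_1$. Since $B\ge0$, the interpolation formula shows that $\mathbb E_\theta[x_vx_v']$ is nondecreasing in $\theta$. Hence
$$\mathbb E_\theta|x_v-x_v'|^2\le D_\varepsilon(v)\le\sigma_L,\qquad v\le t.$$
By (3.5), the responses between two times in $[s,t]$ depend on $x$ only through its values on $[s,t]$. On this interval we therefore have
$$\mathbb E_\theta|r-r'|+\mathbb E_\theta|\tilde r-\tilde r'|\le K_L\sqrt{\sigma_L},\qquad|h^\varepsilon-h_1|\le K\sigma_L.$$
It follows that $|Z^\varepsilon(t,s+1)-Z_1(t,s+1)|\le K_L\sqrt{\sigma_L}$. By (5.2), $Z^\varepsilon(t,s+1)\ge\frac12Z_1(t,s+1)$ when $\sigma_L$ is small enough. This completes the proof. $\square$
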